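\documentclass[12pt,oneside]{amsart}
\usepackage{amsfonts,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\Rk{\mathbb R^k}
\def\Zk{\mathbb Z^k}
\def\Ci{C^\infty}
\def\a{\alpha}
\def\e{\varepsilon}
\def\la{\lambda}
\def\M{\mathcal M}
\def\Pol{\mathcal P}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}

\title[Anosov $\Z^k$ actions with resonances]
{On the classification of Anosov $\Z^k$ actions with resonances}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study totally Anosov actions of $\Zk$, $k\ge2$, on an arbitrary compact
manifold. We prove that every totally nonsymplectic such action is smoothly
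conjugate to an affine action on an infranilmanifold, with no assumption on
resonances, conformality, pinching or joint integrability. More generally, a
transitive totally Anosov action without rank one factors is smoothly conjugate
to an affine action if and only if all periodic orbits have the same Lyapunov
exponents on those coarse Lyapunov distributions that occur in opposite pairs.
\end{abstract}

\maketitle

\section{Introduction}

A smooth action of $\Zk$ on a compact manifold is called Anosov if it contains an
Anosov diffeomorphism. Katok and Spatzier conjectured that for $k\ge2$ such an
action either has a factor of rank one or is smoothly conjugate to an action by
affine automorphisms of an infranilmanifold. Nothing of this kind holds for
$k=1$, since the eigenvalues at periodic points can be changed by a perturbation.

On nilmanifolds the conjecture was proved by Rodriguez Hertz and Wang \cite{RW},
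following work of Fisher, Kalinin and Spatzier \cite{FKS}. There an algebraic
model and a topological conjugacy are available from the start. On an arbitrary
manifold the model has to be built from the dynamics, and the known results
require many Anosov elements.

We call an action {\em totally Anosov} if the rays through its Anosov elements are
dense in $\Rk$. The tangent bundle then splits into {\em coarse Lyapunov
distributions} $E^\chi$, indexed by linear functionals $\chi$ on $\Rk$, and
$a\in\Zk$ contracts $E^\chi$ exactly when $\chi(a)<0$. We call $E^\chi$
{\em symplectic} if a negative multiple of $\chi$ also occurs. The action is
{\em totally nonsymplectic} (TNS) if no $E^\chi$ is symplectic. By a {\em rank one
factor} we mean a topological factor with more than one point on which a subgroup
of rank $k-1$ acts trivially.

Kalinin and Sadovskaya \cite{KS07} classified the TNS actions whose non-trivial
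elements are all Anosov, one of them transitive, under two further assumptions.
The action must be uniformly quasiconformal on each $E^\chi$, and it must be
{\em resonance-free}: no difference of two Lyapunov functionals is proportional
to a third. The second assumption excludes all nonabelian nilmanifolds. In
\cite{KS06} they assumed joint integrability of the coarse Lyapunov foliations
instead. Damjanovi\'c and Xu \cite{DX} removed quasiconformality, but still needed
one of three conditions: absence of resonances, joint integrability, or pinching
of the exponents. Beyond the TNS case, actions with one-dimensional $E^\chi$ were
classified by Spatzier and Vinhage \cite{SV}, after earlier work of Kalinin and
Spatzier \cite{KaSp}. Damjanovi\'c, Spatzier, Vinhage and Xu \cite{DSVX} treated
higher dimensional $E^\chi$ for volume preserving actions with transitive Lyapunov
hyperplanes and a H\"older Oseledets splitting on which the action is conformal.
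This excludes Jordan blocks. The last three papers also deal with $\Rk$ actions,
which we do not consider.

Our main result allows resonances and Jordan blocks at the same time, and assumes
no invariant volume.

\begin{theorem}\label{main}
Let $\a$ be a $\Ci$ action of $\Zk$, $k\ge2$, on a compact connected manifold
$\M$. Assume that
\begin{enumerate}
\item $\a$ is totally Anosov and has a transitive Anosov element;
\item $\a$ has no rank one factors;
\item on each symplectic coarse Lyapunov distribution, all periodic orbits have
the same Lyapunov exponents.
\end{enumerate}
Then $\a$ is $\Ci$ conjugate to an action by affine automorphisms of an
infranilmanifold.
\end{theorem}

Condition (3) is necessary, as it holds for every affine action. Condition (2)
cannot be omitted: the product of de la Llave's example \cite{L} with a hyperbolic
toral automorphism gives a non-algebraic $\Z^2$ action satisfying (1) and (3).
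For totally Anosov TNS actions all three conditions are automatic, which settles
this case of the conjecture.

\begin{corollary}\label{TNS}
Every $\Ci$ totally Anosov TNS action of $\Zk$ on a compact connected manifold is
$\Ci$ conjugate to an affine action on an infranilmanifold.
\end{corollary}

Thus quasiconformality and non-resonance can both be removed from the theorem of
\cite{KS07}, and the three alternative conditions of \cite{DX} are unnecessary.
One can instead remove TNS and non-resonance, and keep a weak form of
quasiconformality. We say that $\a$ is {\em uniformly quasiconformal along}
$\ker\chi$ if $\|Da|_{E^\chi_x}\|\cdot\|(Da|_{E^\chi_x})^{-1}\|$ is bounded over
all $x\in\M$ and all $a$ with $|\chi(a)|\le1$.

\begin{corollary}\label{allAnosov}
Let $\a$ be a $\Ci$ action of $\Zk$, $k\ge2$, on a compact connected manifold, with
every non-trivial element Anosov and one of them transitive. Then $\a$ is $\Ci$
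conjugate to an affine action on an infranilmanifold if and only if it satisfies
(3). This is the case if $\a$ is uniformly quasiconformal along $\ker\chi$ for
each symplectic $E^\chi$.
\end{corollary}

Conditions (2) and (3) also follow from a quantitative form of irreducibility,
which is known for actions by ergodic automorphisms of nilmanifolds \cite{GS}.

\begin{corollary}\label{mixing}
Let $\a$ be a $\Ci$ action of $\Zk$, $k\ge 2$, on a compact connected manifold
satisfying (1), and let $\mu$ be the measure of maximal entropy of a transitive
Anosov element. Assume that there are $C,\eta>0$ such that
$$
\Big|\int u\cdot(v\circ a)\,d\mu-\int u\,d\mu\int v\,d\mu\Big|
\le Ce^{-\eta|a|}\,\|u\|_{\rm Lip}\|v\|_{\rm Lip}
$$
for all $a\in\Zk$ and all Lipschitz functions $u,v$. Then $\a$ is $\Ci$ conjugate
to an affine action on an infranilmanifold.
\end{corollary}

These results fall short of the full conjecture for totally Anosov actions. One
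expects (3) to follow from (1) and (2), and we do not prove this. Also, (2)
excludes topological rank one factors and not only smooth ones.

The main step in the proof of Theorem \ref{main} is the following.

\begin{theorem}\label{smooth}
Under the assumptions of Theorem \ref{main} there is an invariant $\Ci$ splitting
$T\M=\bigoplus E_\la$, indexed by finitely many non-zero linear functionals, such
that every non-zero vector in $E_\la$ has Lyapunov exponent $\la(a)$ under each
$a\in\Zk$.
\end{theorem}

At a resonance the $C^r$ Section Theorem, used in \cite{KS07}, gives only finite
regularity. We instead regard the non-smooth part of an invariant section as a
function on each coarse Lyapunov leaf, defined modulo polynomials, and show that
this function is itself a polynomial. The idea of producing transitive isometry
groups on leaves from the action of $\ker\chi$ is due to Katok and Spatzier
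\cite{KSp}. With Jordan blocks, $\ker\chi$ does not act isometrically on the
leaves. It does so on each step of an invariant flag, and we apply the idea one
step at a time.

Section \ref{prelim} collects definitions and the results that we quote. Section
\ref{proofs} contains the proofs of the two theorems, followed by those of the
corollaries.

\section{Preliminaries}\label{prelim}

Throughout, $\a$ is a $\Ci$ totally Anosov action of $\Zk$, $k\ge2$, on a compact
connected manifold $\M$. An element of $\Zk$ and its diffeomorphism are denoted by
the same letter, so that $nb$ acts as $b^n$.

\subsection{Coarse Lyapunov distributions}

The next statement is well known \cite{KaSp,DX,SV}. We recall the argument because
the definition of a totally Anosov action varies.

\begin{proposition}\label{coarse}
There are a finite set $\Delta$ of non-zero linear functionals on $\Rk$, no two
positively proportional, an invariant H\"older splitting
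$T\M=\bigoplus_{\chi\in\Delta}E^\chi$, and a number $L\ge1$ such that for every
$\e>0$
\begin{equation}\label{growth}
\|Da|_{E^\chi_x}\|\le C_\e\exp\big(\max\{L\chi(a),\chi(a)/L\}+\e|a|\big),
\qquad a\in\Zk,\ x\in\M.
\end{equation}
Each $E^\chi$ is tangent to a foliation $W^\chi$ with uniformly $\Ci$ leaves
diffeomorphic to a Euclidean space.
\end{proposition}

\begin{proof}
The stable projections of the Anosov elements commute with the action, and hence
with each other. Let $E$ be a summand of the finest splitting that they define. It
is a finite intersection of stable distributions, so it is H\"older and integrates
to a foliation as stated. The function $u(a)=\log\sup_x\|Da|_{E_x}\|$ is
subadditive. Hence $U(a)=\lim u(na)/n$ extends to a convex positively homogeneous
function on $\Rk$, with $u(a)\le U(a)+o(|a|)$ and $U(a)+U(-a)\ge0$. The open convex
cone $K=\{U<0\}$ is disjoint from $-K$. Every Anosov element contracts or expands
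$E$, so $K\cup-K$ is dense, and $K$ is a half-space $\{\chi<0\}$. Then $U$ vanishes
on $\ker\chi$, so $U(a)$ depends only on $\chi(a)$. This gives \eqref{growth}.
\end{proof}

We normalize $\Delta$ so that $E^\chi$ is symplectic exactly when $-\chi\in\Delta$.
The {\em Lyapunov hyperplanes} are the $\ker\chi$. By \eqref{growth}, an element is
Anosov if and only if it lies on none of them.

A point is {\em periodic} if its $\Zk$ orbit is finite. These are the periodic
points of any Anosov element. By \eqref{growth}, the moduli of the joint
eigenvalues of the stabilizer of a periodic point on $E^\chi$ have the form
$e^{c\chi}$ with $c>0$. The functionals $c\chi$, counted with multiplicity, are the
exponents in condition (3). If one Anosov element is transitive, then periodic
points are dense. So every Anosov element is topologically mixing, and its stable
and unstable leaves are dense.

Condition (2) says that every continuous map from $\M$ to a metrizable space which
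is invariant under a subgroup of rank $k-1$ is constant.

\subsection{Linear cocycles}

A {\em bundle} will mean a H\"older vector bundle $V$ over $\M$ with a H\"older
action of $\Zk$ by linear maps covering $\a$. For a section $\varphi$ we put
$(a^*\varphi)(x)=a^{-1}\varphi(ax)$. We say that $V$ {\em has exponent} $\la$,
a linear functional, if for every $\e>0$
$$
|av|\le C_\e e^{\la(a)+\e|a|}|v|,\qquad a\in\Zk,\ v\in V.
$$

\begin{theorem}\label{cocycles}
Let $F$ be a H\"older linear cocycle over a transitive Anosov diffeomorphism, with
the same Lyapunov exponents at all periodic orbits.
\begin{itemize}
\item[(a)] $F$ has a dominated splitting into H\"older subbundles, one for each
distinct exponent.
\item[(b)] If all the exponents are zero, then $F$ preserves a flag of H\"older
subbundles and H\"older Riemannian metrics on the successive quotients. Moreover,
$\|F^n\|$ grows at most polynomially in $|n|$.
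\end{itemize}
\end{theorem}

Part (a) is due to DeWitt and Gogolev \cite[Theorem 1.2]{DG}. Their statement for
shifts is applied to a Markov coding, and domination descends by the singular value
criterion of \cite{BG}. Part (b) is \cite[Theorems 3.9 and 3.10]{KS13} combined
with the Liv\v sic theorem.

\subsection{Smoothness along a foliation}

Let $W=W^\chi$. A function is {\em $W$-smooth} if its derivatives of all orders
along $W$ exist and are continuous on $\M$. A bundle is $W$-smooth if it has
trivializations in which the transition maps and the action are both H\"older and
$W$-smooth. The first two statements below are cases of the $C^r$ Section Theorem
\cite{HPS}, and the third follows by induction from Journ\'e's lemma \cite{J}; see
\cite[Section 3.3]{KS07}.

\begin{proposition}\label{Cr}
\begin{itemize}
\item[(a)] Suppose that $b$ contracts $W$ and uniformly expands a $W$-smooth bundle
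$V$. For each $W$-smooth section $\psi$, the equation $b^*\varphi-\varphi=\psi$ has
a unique continuous solution, and this solution is $W$-smooth.
\item[(b)] Suppose that $b$ expands $W$. If $E_1\oplus E_2\subset T\M$ is $W$-smooth,
and $E_1,E_2$ are continuous $b$-invariant distributions with $E_1$ dominating
$E_2$, then $E_1$ is $W$-smooth.
\item[(c)] A function which is $W^\chi$-smooth for all $\chi\in\Delta$ is $\Ci$.
\end{itemize}
\end{proposition}

\subsection{Normal forms}

Suppose that $TW=\bigoplus_cE_{c\chi}$, where $E_{c\chi}$ is a bundle with exponent
$c\chi$. Give the coordinates on $E_{c\chi}$ the weight $c$. A polynomial map
between fibers of $TW$ is of {\em sub-resonance type} if, for each $c$, its
component in $E_{c\chi}$ has weighted degree at most $c$. We allow constant terms.
The following form of the theory of Guysinsky and Katok \cite{GK} is
\cite[Theorem 4.6]{K}; see also \cite{KS16}.

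\begin{theorem}\label{NF}
There are $\Ci$ diffeomorphisms $H_x:W(x)\to T_xW$, with $H_x(x)=0$ and
$D_xH_x={\rm Id}$, which depend continuously on $x$ in the $\Ci$ topology on compact
sets. For $a\in\Zk$ and $y\in W(x)$, the maps $H_{ax}\circ a\circ H_x^{-1}$ and
$H_y\circ H_x^{-1}$ are polynomials of sub-resonance type.
\end{theorem}

\section{Proofs}\label{proofs}

\subsection{Outline of the proof}

In Section \ref{splitting} we obtain a H\"older Lyapunov splitting, and flags on
whose quotients the action is conformal. For TNS actions, such a splitting and flags
were found on a finite cover in \cite{DX}, by a different argument. In Section
\ref{fields} we prove that an invariant family of functions on the leaves of
$W^\chi$, defined modulo polynomials, consists of polynomials. This is where
condition (2) is used. In Section \ref{regularity} we deduce a regularity result for
continuous sections, which yields Theorem \ref{smooth}. In Section \ref{conjugacy}
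the same result gives a smooth invariant connection, and with it Theorem \ref{main}.
The corollaries are proved in Section \ref{corollaries}.

\subsection{The Lyapunov splitting and conformal bundles}\label{splitting}

We begin with a way to compare two periodic orbits.

\begin{lemma}\label{compare}
Let $p$ and $q$ be periodic points and $\chi\in\Delta$. Suppose that for every small
$\delta>0$ there are $z\in\M$ and $a\in\Zk$ with
$$
\dist(z,q)\le\delta,\qquad\dist(az,p)\le\delta,\qquad
\sup_x\|Da^{\pm1}|_{E^\chi_x}\|\le\delta^{-o(1)}\ \text{ as }\delta\to0.
$$
Then $p$ and $q$ have the same exponents on $E^\chi$. The last inequality holds if
$\chi(a)$ stays bounded and $|a|=O(\log(1/\delta))$.
\end{lemma}

\begin{proof}
Let $b$ fix $p$ and $q$, with $\chi(b)\ne0$. The norms and H\"older constants of
$Db^{\pm m}|_{E^\chi}$ grow at most exponentially in $m$. Take $\delta=e^{-Km}$ with
$K$ large. Then the singular values of $Db^m|_{E^\chi}$ at $z$ and at $q$ agree up to
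a bounded factor, and so do those at $az$ and at $p$. Since
$$
D_{az}b^m\circ D_za=D_{b^mz}a\circ D_zb^m,
$$
the singular values at $p$ and at $q$ agree up to a factor $e^{o(m)}$. Their $m$-th
roots converge to the moduli of the eigenvalues of $Db$. The last claim follows from
\eqref{growth}.
\end{proof}

\begin{lemma}\label{nonsymplectic}
If $\a$ satisfies (1) and $E^\chi$ is not symplectic, then all periodic orbits have
the same exponents on $E^\chi$.
\end{lemma}

\begin{proof}
Take $h\in\ker\chi$, $h\ne 0$, on no other Lyapunov hyperplane. Take $b\in\Zk$ close
in direction to $h$, with $\chi(b)>0$. Since $-\chi\notin\Delta$,
\begin{equation}\label{wall}
E^s_b=\bigoplus_{\chi'(h)<0}E^{\chi'}.
\end{equation}
So elements within a bounded distance of $nh$ contract $W^s_b$ exponentially in $n$.

Let $p$ and $q$ be periodic. We may assume that $b$ fixes both. Take
$y\in W^s_b(p)\cap W^u_b(q)$. For some $j=O(\log(1/\delta))$ the point $z=b^{-j}y$ is
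$\delta$-close to $q$. It lies in $W^s_b(p)$, at leafwise distance at most
$\delta^{-C}$ from $p$. Let $a$ be an element of the stabilizer of $p$ nearest to
$nh$. For some $n=O(\log(1/\delta))$ we have $\dist(az,p)\le\delta$, and Lemma
\ref{compare} applies.
\end{proof}

From here to the end of Section \ref{conjugacy} we assume (1), (2) and (3).

\begin{proposition}\label{Lyapunov}
Each $E^\chi$ is a direct sum of invariant H\"older subbundles $E_\la$, where $\la$
runs over finitely many positive multiples of $\chi$ and $E_\la$ has exponent $\la$.
\end{proposition}

\begin{proof}
By (3) and Lemma \ref{nonsymplectic}, Theorem \ref{cocycles}(a) applies to
$Db|_{E^\chi}$ for an Anosov element $b$. The dominated splitting is unique, so the
whole action preserves it. On the summand with exponent $\la(b)$, Theorem
\ref{cocycles}(b) applied to $e^{-\la(b)}Db$ gives the required estimate for the
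multiples of $b$. Any $a$ can be written as $nb+a'$ with $|\chi(a')|\le|\chi(b)|$ and
$|n|+|a'|=O(|a|)$, and \eqref{growth} applies to $a'$.
\end{proof}

Fix $\chi\in\Delta$ and put $W=W^\chi$. We call a $W$-smooth bundle $V$
{\em conformal with exponent} $\la$ if it carries
\begin{itemize}
\item a continuous Riemannian metric with $|av|=e^{\la(a)}|v|$ for all $a$ and $v$, and
\item an invariant, flat, $W$-smooth connection along $W$ which preserves this metric.
\end{itemize}
As the leaves are simply connected, parallel transport identifies the fibers of $V$
over each leaf. Duals, tensor products and symmetric powers of conformal bundles are
conformal.

\begin{lemma}\label{flag}
Let $V$ be a $W$-smooth bundle with exponent $\la$. Then $V$ has a unique continuous
invariant connection along $W$. It is flat and $W$-smooth, and $V$ has an invariant
flag of parallel subbundles whose successive quotients are conformal with exponent
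$\la$.
\end{lemma}

\begin{proof}
Multiplying the action by $e^{-\la}$, we may assume that $\la=0$. Let $b$ contract
$W$. The connections along $W$ form an affine space over the sections of
$T^*W\otimes\End V$, and $b$ expands this bundle. By Proposition \ref{Cr}(a) there is
a unique continuous $b$-invariant connection, and it is $W$-smooth. By uniqueness the
whole action preserves it. Its curvature is a continuous invariant section of
$\Lambda^2T^*W\otimes\End V$, which $b$ also expands, so the curvature is zero.

Let $b_0$ be an Anosov element. Suppose that a H\"older $b_0$-invariant section $s$
of a bundle with exponent $0$ vanishes at a point $x$. For $y\in W^s_{b_0}(x)$ the
vectors $s(b_0^ny)$ decay exponentially, while $b_0^{-n}$ grows subexponentially on
the fibers. Hence $s(y)=0$, and $s\equiv0$ since the leaf is dense. It follows that
the H\"older $b_0$-invariant quadratic forms on $V$ make up a finite-dimensional
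space. The same remark applied to exterior powers shows that each of them has
constant rank.

The positive semidefinite forms are a closed convex cone in this space, containing no
line. The cone is non-zero, since by Theorem \ref{cocycles}(b) it contains the
pullback of a metric on a quotient of $V$. The group $\Zk$ acts linearly and
preserves the cone, so it has a common eigenvector $q$ there. Indeed, one generator
has an eigenvector in the cone by the Perron--Frobenius theorem, the next generator
preserves the intersection of the cone with that eigenspace, and so on. The
eigenvalues equal $1$ because $V$ has exponent $0$. So $q$ is invariant.

The form $q$ is parallel. For $y\in W(x)$, the difference between $q(b^ny)$ and the
parallel translate of $q(b^nx)$ decays exponentially, by H\"older continuity. Pulling
back by $b^n$ shows that this difference vanishes for $n=0$. Thus $\ker q$ is a
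parallel invariant subbundle and $V/\ker q$ is conformal. We conclude by induction on
the rank.
\end{proof}

\subsection{Invariant fields on the leaves}\label{fields}

We first adapt the normal forms to the flags.

\begin{lemma}\label{charts}
There are conformal bundles $Q_1,\dots,Q_r$ with exponents $c_i\chi$, where
$c_1\ge\dots\ge c_r>0$, and charts
$$
t=(t_1,\dots,t_r):W(x)\to Q_1(x)\oplus\dots\oplus Q_r(x)
$$
centered at $x$ and continuous in $x$ in the $\Ci$ topology, with the following
property. Each change of base point within a leaf, and each map $a:W(x)\to W(ax)$,
has the form
\begin{equation}\label{triangular}
t_i\mapsto L_it_i+p_i(t_{i+1},\dots,t_r),\qquad i=1,\dots,r.
\end{equation}
Here $p_i$ is a polynomial of weighted degree at most $c_i$, where $t_j$ has weight
$c_j$. The map $L_i$ is the parallel transport in $Q_i$ in the first case, and the
action of $a$ on $Q_i$ in the second.
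\end{lemma}

\begin{proof}
By Proposition \ref{Cr}(b), the sums $\bigoplus_{c'\ge c}E_{c'\chi}$ are $W$-smooth.
Their successive quotients $G_c$ are $W$-smooth bundles with exponents $c\chi$, and
$G_c$ is continuously identified with $E_{c\chi}$.

The $E_{c\chi}$ component of a sub-resonance polynomial is a linear function of the
$E_{c\chi}$ coordinate plus a polynomial in the coordinates of smaller weight. For
$H_{ax}\circ a\circ H_x^{-1}$, this linear function is the action of $a$ on $G_c$. For
$H_y\circ H_x^{-1}$, it is the map $L_{x,y}:G_c(x)\to G_c(y)$ induced by
$(D_yH_x)^{-1}$. The maps $L_{x,y}$ are smooth in $y$, satisfy
$L_{y,z}L_{x,y}=L_{x,z}$, and commute with the action. So they are the parallel
transport of a continuous invariant connection along $W$, which must be the
connection of Lemma \ref{flag}. In particular, they preserve the flag in $G_c$.

Let $Q_1,\dots,Q_r$ be the quotients of all these flags, ordered by decreasing $c$,
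and for equal $c$ starting from the smallest subbundle. Splitting the flags by
orthogonal complements identifies $T_xW$ with $\bigoplus Q_i(x)$, continuously in
$x$. With this identification the maps $H_x$ are the required charts.
\end{proof}

The next lemma treats a single step of the flag. Spaces of continuous functions carry
the topology of uniform convergence on compact sets, and $\Pi_N$ denotes the
polynomials of ordinary degree at most $N$.

\begin{lemma}\label{step}
Let $Q$ and $V$ be conformal bundles with exponents $c\chi$ and $c'\chi$, and let
$(N+1)c\ne c'$. Suppose that the classes $g_x\in C(Q_x,V_x)/\Pi_N$ depend
continuously on $x\in\M$ and satisfy the following, modulo $\Pi_N$:
\begin{itemize}
\item[(i)] $g_{ax}(a\,\cdot)=a\,g_x(\cdot)$ for all $a\in\Zk$ and $x\in\M$;
\item[(ii)] for every $x$ and every $v\in Q_x$ there are $y\in\M$ and linear
isometries $L:Q_y\to Q_x$ and $A:V_y\to V_x$ with $Ag_y(\cdot)=g_x(v+L\,\cdot)$.
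\end{itemize}
Then $g_x=0$ for all $x$.
\end{lemma}

\begin{proof}
Let $d$ and $m$ be the ranks of $Q$ and $V$. Writing $g_x$ in orthonormal frames gives
a continuous map $x\mapsto[g_x]$ from $\M$ to the metrizable space
$$
Z=\big(C(\R^d,\R^m)/\Pi_N\big)\big/\big(O(d)\times O(m)\big).
$$
The formula $(\sigma_sg)(u)=e^{c's}g(e^{-cs}u)$ defines a continuous flow on $Z$, and
(i) gives $[g_{ax}]=\sigma_{\chi(a)}[g_x]$.

We claim that $[g_x]$ does not depend on $x$. If $\chi(\Zk)$ is discrete, then
$\Zk\cap\ker\chi$ has rank $k-1$ and leaves $[g_x]$ invariant, so the claim follows
from (2). Otherwise $\chi$ maps the stabilizer of each periodic point $p$ onto a dense
subgroup of $\R$, so the flow fixes $[g_p]$. Periodic points are dense, so the flow
fixes every $[g_x]$. Then $[g_x]$ is invariant under $\Zk$, and the claim follows
again.

Fix $x$. Let $\Phi$ be the finite-dimensional space of real functions on $Q_x$ spanned
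by the components of $g_x$ and the polynomials of degree at most $N$. Let $G$ be the
group of affine isometries $h$ of $Q_x$ with $\Phi\circ h=\Phi$. It is closed, and
hence a Lie group. By (ii) and the claim, $G$ is transitive on $Q_x$, so
$h\mapsto h(0)$ is a surjective submersion. The representation of $G$ on $\Phi$ is
continuous, and therefore smooth. So $h\mapsto F(h(0))$ is smooth for every
$F\in\Phi$, and $g_x$ is $\Ci$.

The number $|D^{N+1}g_x(0)|$ is now well defined, and by the claim it does not depend
on $x$. By (i) it is multiplied by $e^{(c'-(N+1)c)\chi(a)}$ when $x$ is replaced by
$ax$. Hence it is zero. By (ii), $D^{N+1}g_x$ vanishes identically.
\end{proof}

Let $V$ be conformal with exponent a real multiple of $\chi$. By parallel transport,
a section of $V$ over $W(x)$ is a $V_x$-valued function of $t$. Let $\Pol_w$ be the
space of such functions that are polynomials of weighted degree at most $w$. By
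\eqref{triangular}, this finite-dimensional space does not depend on the base point
and is preserved by the action.

An {\em invariant field} $f$ assigns to each leaf of $W$ a continuous section of $V$
over it, defined modulo $\Pol_w$ for a fixed $w\ge0$. We require that the action carry
these classes to one another, and that the class $f_x$, written in the chart centered
at $x$, depend continuously on $x$. The field is {\em polynomial} if there is $w'$
such that all $f_x$ lie in $\Pol_{w'}$. Increasing $w$ turns an invariant field into
another one and does not affect this property.

\begin{proposition}\label{polynomial}
Every invariant field is polynomial.
\end{proposition}

\begin{proof}
Let $S_i$ be the statement of the proposition for all $V$ and all fields that have
representatives independent of $t_1,\dots,t_i$. By \eqref{triangular}, this property
does not depend on the base point. The statement $S_r$ is trivial, and $S_0$ is the
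proposition. Assume $S_i$, and let $f$ have representatives that depend only on
$t_i,\dots,t_r$.

We first show that $f$ is polynomial in $t_i$. Let $c'\chi$ be the exponent of $V$.
Take $N\ge w/c_i$ with $(N+1)c_i\ne c'$, and let $g_x$ be the restriction of $f_x$ to
the subspace $Q_i(x)$, modulo $\Pi_N$. It depends continuously on $x$. In charts
centered at $x$ and $ax$, the map $a$ fixes the origin. So it preserves the subspace
$t_{i+1}=\dots=t_r=0$, and acts there on $t_i$ by $L_i$. This gives condition (i) of
Lemma \ref{step}.

Now let $y\in W(x)$ have coordinates $(v_1,\dots,v_r)$. The change from the chart at
$y$ to the chart at $x$ sends $u\in Q_i(y)$ to a point whose last coordinates are
\begin{equation}\label{slice}
(t_i,t_{i+1},\dots,t_r)=(v_i+L_iu,\;v_{i+1},\dots,v_r).
\end{equation}
Taking $v_j=0$ for $j\ne i$ gives condition (ii). By Lemma \ref{step}, all $g_y$
vanish modulo $\Pi_N$. Using \eqref{slice} for arbitrary $y$, we see that $f_x$ is a
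polynomial in $t_i$ of degree at most $N$, whose coefficients are continuous functions
of $t_{i+1},\dots,t_r$.

We now lower this degree. Suppose that $f$ has representatives which are independent
of $t_1,\dots,t_{i-1}$ and have degree at most $j$ in $t_i$. Let $\hat f$ be the
coefficient of degree $j$. It takes values in the conformal bundle
$\Sym^jQ_i^*\otimes V$, whose exponent is $(c'-jc_i)\chi$, and it is defined modulo
$\Pol_w$. Under a map \eqref{triangular}, the terms $p_i$ contribute only to lower
degrees in $t_i$. So $\hat f$ transforms as a section of this bundle: it is
independent of the base point and invariant under the action. Up to the factor $j!$,
it is the $j$-th finite difference of $f$ in $t_i$. Finite differences preserve
$\Pol_w$, so $\hat f_x$ depends continuously on $x$.

Thus $\hat f$ is an invariant field independent of $t_1,\dots,t_i$, and by $S_i$ it is
polynomial. After increasing $w$ we can discard the term of degree $j$. Doing this for
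$j=N,\dots,0$ shows that $f$ is polynomial, which proves $S_{i-1}$.
\end{proof}

\subsection{Proof of Theorem \ref{smooth}}\label{regularity}

Call a $W$-smooth bundle {\em admissible} if it has an invariant flag of $W$-smooth
subbundles with conformal quotients. The quotients may have different exponents. Duals
and tensor products of admissible bundles are admissible.

\begin{proposition}\label{sections}
Let $\varphi$ be a continuous section of an admissible bundle $V$. If
$\psi_a=a^*\varphi-\varphi$ is $W$-smooth for every $a\in\Zk$, then $\varphi$ is
$W$-smooth.
\end{proposition}

\begin{proof}
It is enough to treat conformal $V$. Indeed, let $V/V'$ be the top quotient of the
flag. If the image of $\varphi$ in $V/V'$ is $W$-smooth, lift it to a $W$-smooth
section $s$ of $V$. Then $\varphi-s$ is a section of $V'$ satisfying the same
hypothesis, and we can use induction.

So let $V$ be conformal with exponent $\omega$. If $\omega$ is not a real multiple of
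$\chi$, there is $b$ with $\chi(b)<0<\omega(b)$, and Proposition \ref{Cr}(a) applies.
Assume from now on that $\omega\in\R\chi$, and fix $b$ with $\chi(b)<0$.

Let $P^n_x$ be the map $b^n:W(x)\to W(b^nx)$ written in the charts. These polynomials
have bounded degree, and $b$ contracts $W$ exponentially. So there is $\kappa>0$ such
that on any fixed ball $\|P^n_x\|_{C^\ell}\le C_\ell e^{-\kappa n}$ for all $\ell$,
uniformly in $x$. Choose $N$ with $(N+1)\kappa>|\omega(b)|$, and put $w=Nc_1$, so that
$\Pi_N\subset\Pol_w$.

For a $W$-smooth section $\psi$, let $T_y\psi$ be its Taylor polynomial of degree $N$
at the origin of the chart centered at $y$. On $W(x)$ put
$$
R^n_x\psi=(b^n)^*\big(\psi-T_{b^nx}\psi\big).
$$
This section agrees with $(b^n)^*\psi$ modulo $\Pol_w$. In parallel frames, $b^n$ acts
on $V$ over the leaf by a constant similarity of ratio $e^{n\omega(b)}$. Hence
Taylor's formula and the chain rule give, on any fixed ball and uniformly in $x$,
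\begin{equation}\label{remainder}
\|R^n_x\psi\|_{C^\ell}\le C_\ell\,e^{(|\omega(b)|-(N+1)\kappa)n}.
\end{equation}
In particular, $(b^n)^*\psi\to0$ modulo $\Pol_w$. Since
$(b^n)^*\varphi=\varphi+\sum_{j<n}(b^j)^*\psi_b$, the limit
$$
f=\lim_{n\to\infty}(b^n)^*\varphi\quad\text{modulo }\Pol_w
$$
exists on every leaf. In the chart at $x$ it is represented by $\varphi+s_x$, where
$s_x=\sum_{j\ge0}R^j_x\psi_b$. By \eqref{remainder}, $s_x$ is $\Ci$ and depends
continuously on $x$ in the $\Ci$ topology. Moreover, for every $a\in\Zk$,
$$
a^*f=\lim_{n\to\infty}(b^n)^*(\varphi+\psi_a)=f.
$$
So $f$ is an invariant field. By Proposition \ref{polynomial}, the functions
$\varphi+s_x$ are polynomials of bounded degree. They depend continuously on $x$ in
the $C^0$ topology, and hence in the $\Ci$ topology. Subtracting $s_x$ shows that
$\varphi$ is $W$-smooth.
\end{proof}

\begin{proof}[Proof of Theorem \ref{smooth}]
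Let $T\M=\bigoplus E_\la$ be the splitting of Proposition \ref{Lyapunov}, and fix
$W=W^\chi$. Choose $b$ with $\chi(b)>0$ for which the numbers $\la(b)$ are distinct. By
Proposition \ref{Cr}(b), the sums $\bigoplus_{\la(b)\ge\tau}E_\la$ are $W$-smooth. Each
successive quotient has a single exponent, so by Lemma \ref{flag} the bundle $T\M$ is
admissible. Then so is $\End T\M$.

The projection $\pi_\la$ onto $E_\la$ along the other summands is a continuous
invariant section of $\End T\M$. By Proposition \ref{sections} it is $W$-smooth. This
holds for every $\chi$, so $\pi_\la$ is $\Ci$ by Proposition \ref{Cr}(c).
\end{proof}

\subsection{Smooth conjugacy to an affine action}\label{conjugacy}

Fix $\la$. The connections on $E_\la$ in the directions of $E_\la$ form an affine space
over the sections of the smooth bundle $V=E_\la^*\otimes E_\la^*\otimes E_\la$, which has
exponent $-\la\ne0$. Let $\nabla^0$ be a smooth such connection, and let $\la(b)<0$. Then
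$b^*$ contracts the continuous sections of $V$. So there is a unique continuous section
$\varphi$ for which $\nabla^\la=\nabla^0+\varphi$ is $b$-invariant. By uniqueness,
$\nabla^\la$ is invariant under the whole action. Hence
$a^*\varphi-\varphi=\nabla^0-a^*\nabla^0$ is smooth for every $a$. By Lemma \ref{flag},
$V$ is admissible along each $W^\chi$. Propositions \ref{sections} and \ref{Cr}(c) now
show that $\varphi$ is $\Ci$.

We finish as in \cite[Section 3.5]{KS07}. The formula
$$
\nabla_XY=\sum_\la\nabla^\la_{\pi_\la X}\,\pi_\la Y
+\sum_{\la\ne\la'}\pi_{\la'}[\pi_\la X,\pi_{\la'}Y]
$$
defines an invariant $\Ci$ connection on $\M$. By Theorem \ref{smooth}, every Anosov
element has $\Ci$ stable and unstable distributions. Benoist and Labourie \cite{BL} proved
that a $\Ci$ Anosov diffeomorphism with $\Ci$ stable and unstable distributions which
preserves a $\Ci$ connection is $\Ci$ conjugate to a hyperbolic affine automorphism of an
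infranilmanifold. Every diffeomorphism commuting with such an automorphism is affine
\cite{H,PY}. So the conjugacy makes the whole action affine, and Theorem \ref{main} is
proved. \qed

\subsection{Proofs of the corollaries}\label{corollaries}

\begin{proof}[Proof of Corollary \ref{TNS}]
Condition (3) is vacuous. Also $k\ge2$, since an Anosov element has both stable and
unstable directions.

We check transitivity. For an Anosov element $b$, let $X_b(x)$ be the set of points
reached from $x$ by a leg in $W^s_b$ followed by a leg in $W^u_b$. Suppose that $b$ and
$b'$ are separated by a single Lyapunov hyperplane, with $\chi(b)<0<\chi(b')$. By TNS,
$$
E^s_b=E^s_{b'}\oplus E^\chi\quad\text{and}\quad E^u_{b'}=E^\chi\oplus E^u_b.
$$
In the leaves of $W^s_b$, the foliations $W^s_{b'}$ and $W^\chi$ have a local product
structure. It is global, because $b$ contracts these leaves and preserves both foliations.
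The same holds for $W^\chi$ and $W^u_b$ in the leaves of $W^u_{b'}$. So $X_b(x)$ and
$X_{b'}(x)$ both consist of the points reached by successive legs in $W^s_{b'}$, $W^\chi$
and $W^u_b$.

Crossing the hyperplanes one at a time, we get $X_b(x)=X_{-b}(x)$ for all $x$. Thus the
order of the two legs can be reversed, and $X_b(x)$ is saturated by both foliations. It is
therefore open and closed, and equals $\M$. So every stable leaf meets every unstable leaf.
A repeller of $b$ is a union of stable leaves and an attractor is a union of unstable
leaves, so they meet and are the same basic set. This set is saturated by both foliations,
hence equals $\M$, and $b$ is transitive.

To check (2), let $\Gamma\subset\Zk$ have rank $k-1$. If its span is not a Lyapunov
hyperplane, then $\Gamma$ contains an Anosov element, which is transitive. If its span is
$\ker\chi$, take a non-zero $h\in\Gamma$ on no other Lyapunov hyperplane. By \eqref{wall},
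$h$ contracts the stable leaves of an Anosov element. Continuous $h$-invariant functions
are constant on these leaves, which are dense. In both cases every continuous
$\Gamma$-invariant function is constant.
\end{proof}

The proof of the next lemma adapts a closing argument from \cite[Section 3.2]{KS07}.

\begin{lemma}\label{bounded}
If $\a$ satisfies (1) and is uniformly quasiconformal along $\ker\chi$, then
$\|Da|_{E^\chi_x}\|$ is bounded over $x\in\M$ and $|\chi(a)|\le1$.
\end{lemma}

\begin{proof}
Let $\beta(a,x)=\log|\det Da|_{E^\chi_x}|$. By quasiconformality it is enough to bound
this H\"older cocycle. Take $h\in\ker\chi$, $h\ne 0$, on no other Lyapunov hyperplane. Let
$\mathcal C\subset\ker\chi$ be a closed convex cone with $h$ in its interior which meets
the other hyperplanes only at $0$. Let $\Sigma$ be the set of $a\in\Zk$ within distance $R$
of $\mathcal C$. For a large fixed $R$, every $a$ with $|\chi(a)|\le1$ is a difference of
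two elements of $\Sigma$. It suffices to bound $\beta$ from above on $\Sigma\times\M$: the
same bound for $-\Sigma$ then gives a lower bound, since $\beta(a,x)=-\beta(-a,ax)$.

Take an Anosov element $b$ close in direction to $h$, with $\chi(b)>0$. Then
$E^u_b=E^\chi\oplus E^+$, where $a^{-1}$ contracts $E^+$ arbitrarily strongly for large
$a\in\Sigma$. Let $B(x,\rho)$ denote the closed $\rho$-ball in $W^u_b(x)$, for a metric
adapted to $b$. The cocycle identity gives
\begin{equation}\label{identity}
\beta(a,x)-\beta(a,b^nx)=\beta(nb,x)-\beta(nb,ax).
\end{equation}
Letting $n\to-\infty$ and using H\"older continuity, we find $C$, independent of $a$, with
\begin{equation}\label{distortion}
|\beta(a,x)-\beta(a,y)|\le C\quad\text{if }y\in B(x,2)\text{ and }ay\in B(ax,2).
\end{equation}

Fix a small $\delta>0$. Since $b$ is mixing, there is $m$ such that $b^mB(x',1)$ meets the
stable $\delta$-ball of $x$ for all $x,x'\in\M$. Take $x'=ax$. The local product structure
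then gives a continuous map $\theta:B(x,\delta)\to B(ax,2)$ such that $b^m\theta(y)$ lies
in the local stable leaf of $y$.

Suppose that $a\in\Sigma$ and that both $|a|$ and $\beta(a,x)$ are large. By
\eqref{distortion} and quasiconformality, $a^{-1}$ contracts $E^u_b$ by a factor less than
$\delta/2$ at each point of $B(ax,2)$ that it maps into $B(x,\delta)$. Following paths from
$ax$, we see that $a^{-1}B(ax,2)\subset B(x,\delta)$. By Brouwer's theorem, $a^{-1}\theta$
has a fixed point $y$. So $a'=a+mb$ maps $y$ into its local stable leaf.

Any accumulation point $y_*$ of the sequence $b^ny$, $n\to+\infty$, is then fixed by $a'$.
By \eqref{identity}, $\beta(a',y)-\beta(a',y_*)$ is bounded. By \eqref{growth} applied to
the powers of $a'$, we have $|\beta(a',y_*)|\le L|\chi(a')|\dim E^\chi$, which is bounded.
Hence $\beta(a,y)$ is bounded, and by \eqref{distortion} so is $\beta(a,x)$.
\end{proof}

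\begin{proof}[Proof of Corollary \ref{allAnosov}]
Condition (1) is clear. Every subgroup of rank $k-1$ contains an Anosov element, which is
transitive, so (2) holds. This gives the first statement.

For the second, note that each $\chi$ is injective on $\Zk$, so it maps every subgroup of
finite index onto a dense subgroup of $\R$. Let $p$ and $q$ be periodic and $\delta>0$. By
transitivity and density of periodic points, there are a periodic point $z$ and $a_0\in\Zk$
with $\dist(z,q)<\delta$ and $\dist(a_0z,p)<\delta$. Adding to $a_0$ a suitable element of
the stabilizer of $z$, we get $a$ with $az=a_0z$ and $|\chi(a)|\le1$. Lemmas \ref{bounded}
and \ref{compare} now give (3).
\end{proof}

\begin{proof}[Proof of Corollary \ref{mixing}]
The measure $\mu$ is invariant under $\a$ by uniqueness, and it has full support. Every
non-trivial element is mixing, so (2) holds. By the Gibbs property, balls of small radius
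$\delta$ have measure at least $\delta^D$ for some fixed $D$. Apply the mixing estimate to
Lipschitz bump functions supported in the $\delta$-balls around two periodic points $q$ and
$p$. For a suitable constant $K$, every $a$ with $|a|\ge K\log(1/\delta)$ then maps some
point of the first ball into the second. Such an $a$ can be chosen within a bounded distance
of $\ker\chi$, with $|a|=O(\log(1/\delta))$. Lemma \ref{compare} gives (3).
\end{proof}

\end{document}
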